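\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Rees}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\td}{\tilde{\delta}}
\newcommand{\Pui}[1]{#1\{\!\{s\}\!\}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincor}{Corollary}
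\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{definitions}[subsubsection]{Definitions}
\newtheorem{nothing}[subsubsection]{}
\newtheorem*{mainproblem}{Main Problem}

\title{The Polynomial Automorphisms of the Compact Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every real polynomial automorphism of a compact simple group $\SO(n)$, $\SU(n)$ or $\Sp(n)$, $n\geq 2$, is an isometry of the bi-invariant metric if and only if $n-1$ is a power of $2$. We also show that $F_4$ has this property and that $G_2$ does not.
\end{abstract}

\section*{Introduction}

A compact connected Lie group is the set of real points of a real algebraic group $G$, whose coordinate ring $\RR[G]$ is the ring of matrix coefficients. A \textit{polynomial automorphism} of the group is an automorphism of the affine variety $G$, that is, a polynomial bijection of $G(\RR)$ with polynomial inverse. When $G$ is simple, the isometries of its bi-invariant metric are the maps
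\begin{equation}\label{isometries}
g\mapsto a\,\alpha(g)^{\pm1},
\end{equation}
where $a\in G(\RR)$ and $\alpha$ is a group automorphism (see e.g. \cite{DP}). All of these are polynomial. The complex variety $G_\CC$ has many more automorphisms, because it carries actions of the additive group $\mathbb{G}_a$. A compact group carries no such action, but this alone does not force polynomial automorphisms to be isometries, as the map $(g,h)\mapsto(g,gh)$ of $\SU(2)\times\SU(2)$ shows.

\begin{mainproblem}
For which compact simple groups is every polynomial automorphism an isometry?
\end{mainproblem}

The corresponding question for spheres was raised by Totaro \cite{Totaro}, who proved that the automorphism group of $S^n$ is $\mathrm{O}(n+1)$ when $n$ is a power of $2$. The two questions meet at $S^3=\SU(2)$, the first sphere not covered by his theorem. The Main Problem is also a precise form of the question, studied by Popov \cite{PopovVar}, of how far the underlying variety of an algebraic group determines the group law. For commutative groups, the automorphisms of the underlying variety are studied in \cite{Dill}. We know of no published answer for any compact simple group. Totaro's proof relies on the divisor at infinity not being ruled, and this already fails for $\SU(2)$.

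We solve the problem for all classical groups, and for $G_2$ and $F_4$. The groups $E_6$, $E_7$ and $E_8$ are left open.

\begin{maintheorem}
Let $G$ be a compact connected simple Lie group which is not of type $E$. Every polynomial automorphism of $G$ is an isometry if and only if $G$ is locally isomorphic to one of
$$\SO(2^k+1)\ \ (k\geq1),\qquad \SU(2^k+1)\ \ (k\geq 0),\qquad \Sp(2^k+1)\ \ (k\geq0),\qquad F_4.$$
\end{maintheorem}

\begin{maincor}
Let $G$ be a compact connected simple Lie group which is not of type $E$. Then $G$ is in the above list if and only if its group law and the opposite law are the only real algebraic group laws on the variety $G$ with the given identity element.
\end{maincor}

Here is an outline of the proof. The listed groups acquire relative rank one over a suitable field extension of $\RR$. A cocharacter defined over this field filters $\RR[G]$, and so degenerates $G$ to an affine cone $Y$, as in \cite{PopovContr,Vinberg}. By the homogenization technique of Kaliman and Makar-Limanov \cite{KML}, it suffices to prove that $Y$ admits no non-trivial $\mathbb{G}_a$-action.

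Such actions on cones are usually excluded by excluding cylinders, following Kishimoto, Prokhorov and Zaidenberg \cite{KPZ}. We do this by a parity argument. Let $N(\delta)$ be the number of affine lines through the generic point of $Y$ whose behaviour at infinity is prescribed by a degree function $\delta$. A $\mathbb{G}_a$-action produces a $\delta$ with $N(\delta)=1$. On $G$ itself the analogous numbers are even, because $G$ contains no affine line over a formally real field. We compare the two counts by a formula in the spirit of the degeneration formula of Gromov--Witten theory \cite{Li}. It is proved directly, with a factorization lemma of the kind used in formal patching \cite{HH}. The formula is triangular, and it follows that every $N(\delta)$ is even. The singularities of $Y$ are in general not isolated, and the rank one condition is what allows us to avoid them.

For the remaining groups we twist a fibration $G\to G/H=S^p$ by a polynomial map $S^p\to H$ (compare the twisting maps in \cite{HM}). This requires non-constant polynomial maps between spheres. Wood \cite{Wood} showed that there is none from $S^n$ to $S^{n-1}$ when $n$ is a power of $2$. The classical Hopf constructions provide one for many other values of $n$. Since we need all the other values, we include a construction.

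\medskip

Section \ref{sec:prelim} contains the preliminaries and the definition of $N(\delta)$. In Section \ref{sec:reduction} we study the cone $Y$ and reduce the problem to its rigidity. Section \ref{sec:parity} proves the parity theorem, and Section \ref{sec:main} proves the Main Theorem and its Corollary. Section \ref{sec:E} comments on type $E$.

\section*{Assumptions, Conventions and Notation}

\begin{itemize}
\item All fields have characteristic zero. The integer $1$ counts as a power of $2$.
\item A simple group is one with simple Lie algebra. We use the same letter for a compact Lie group and for the associated real algebraic group. Its \textit{rank over} a field $E\supseteq\RR$ is the dimension of a maximal split torus of $G_E$.
\item For Laurent series in $t^{-1}$, the words \textit{degree} and \textit{leading term} refer to the highest power of $t$. The symbol $O(t^j)$ stands for a series of degree at most $j$.
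\item $\Pui{K}=\bigcup_{e\geq1}K((s^{1/e}))$ is the field of Puiseux series over $K$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Degree functions and locally nilpotent derivations}

\begin{nothing}
A \textit{degree function} on a $k$-domain $R$ is a map $\delta:R\setminus\{0\}\to\NN$ such that $-\delta$ extends to a valuation of $\Frac R$ which is trivial on $k$. We extend $\delta$ to $\Frac R$ accordingly, with $\delta(0)=-\infty$, and we speak of its residue field.
\end{nothing}

\begin{nothing}\label{lnd}
A $k$-domain $B$ is \textit{rigid} if it has no non-zero locally nilpotent derivation. Let $D$ be such a derivation and let $K_0=\Frac(\ker D)$. Then there is $t\in B$ such that the localization of $B$ at $\ker D\setminus\{0\}$ is the polynomial ring $K_0[t]$ (see \cite[Chapter 1]{Freudenburg}).
\end{nothing}

\subsection{Sums of squares and groups of rank one}

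\begin{nothing}\label{quadratic}
Call a field $E\supseteq\RR$ \textit{$m$-real} if $x_1^2+\dots+x_m^2$ is anisotropic over $E$. Thus $E$ is formally real when it is $m$-real for all $m$. We use the following facts (see \cite{Lam}).
\begin{enumerate}[\rm(a)]
\item (Springer) An extension of odd degree of an $m$-real field is $m$-real.
\item If $E$ is $m$-real then so is $E((x))$. Hence so is the function field of an $E$-variety with a smooth $E$-point.
\item (Pfister) If $m$ is a power of $2$, then some $m$-real field is not $(m+1)$-real.
\end{enumerate}
\end{nothing}

\begin{definition}\label{defR}
A compact simple group has \textit{property} (R) if, for some $m$, it has rank at most one over every $m$-real field and rank one over some $m$-real field.
\end{definition}

\begin{lemma}\label{listR}
The groups listed in the Main Theorem have property {\rm(R)}.
\end{lemma}
\begin{proof}
The rank is invariant under isogeny. For $\SO(n)$, $\SU(n)$ and $\Sp(n)$, let $m$ be $n-1$, $2(n-1)$ and $4(n-1)$ respectively. Over an $m$-real field, the corresponding algebra $\RR$, $\CC$ or $\mathbb{H}$ remains a division algebra, and the rank of the group is the Witt index of the standard hermitian form in $n$ variables. The form in $n-1$ variables is anisotropic, so this index is at most one. It equals one over the field given by \ref{quadratic}(c).

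For $F_4$, the automorphism group of the Albert algebra of hermitian octonion matrices, let $m=8$. A group of type $F_4$ is split or has rank at most one \cite{Tits}, and it is split only if the coordinate octonion algebra is split \cite[Chapters 5 and 7]{SV}. This does not happen over an $8$-real field. Over a field which is not $9$-real, the subgroup $\Spin(9)$ is isotropic.
\end{proof}

\subsection{\'Etale cylinders}

\begin{definition}\label{triple}
Let $R$ be a finitely generated $k$-domain of dimension $n$. Let $X^\circ$ be a non-empty smooth open subset of $\Spec R$, and let $\omega$ be a generator of $\Omega^n_{X^\circ/k}$. We call $(R,X^\circ,\omega)$ a \textit{volume triple} if the following holds for every algebraically closed field $P\supseteq k$ and every injective $k$-homomorphism $\psi:R\to P[t]$:
\begin{quote}
the form $\psi^*\omega$ lies in $\Omega^n_{P[t]/k}$, and it is divisible by $t-a$ for each $a\in P$ whose image in $\Spec R$ is not in $X^\circ$.
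\end{quote}
This is automatic when $X^\circ=\Spec R$.
\end{definition}

In this subsection we fix a volume triple, put $F=\Frac R$, and fix an algebraic closure $\bar F$.

\begin{definitions}
A \textit{frame} for a degree function $\delta$ on $R$ is a tuple $(y_1,\dots,y_n)$ in $F$ such that
\begin{itemize}
\item $y_1,\dots,y_{n-1}$ have degree $0$ and their residues are algebraically independent over $k$;
\item $\delta(y_n)=1$;
\item $\omega=g\,dy_1\wedge\dots\wedge dy_n$ with $\delta(g)=0$.
\end{itemize}
We say that $\delta$ is \textit{special} if it has a frame.

A \textit{cylinder} of $R$ is a ring $C=K[t]$ with $R\subseteq C\subseteq\bar F$, where $K\supseteq k$ is an algebraically closed field and $t$ is transcendental over $K$. The ring $C$ determines $K$, and it determines $t$ up to an affine substitution. The \textit{type} of $C$ is the restriction of $\deg_t$ to $R$. We write $N(\delta)$ for the number of cylinders of type $\delta$.

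Given a transcendence basis $z_1,\dots,z_{n-1}$ of $K/k$, put $dz=dz_1\wedge\dots\wedge dz_{n-1}$, $\partial_i=\partial/\partial z_i$ for $i<n$, and $\partial_n=\partial/\partial t$. The cylinder is \textit{\'etale} if $\omega=c\,dz\wedge dt$ with $c\in K^*$. This does not depend on the choice of $z$ and $t$.
\end{definitions}

\begin{lemma}\label{descent}
Let $y_1,\dots,y_n\in F$ with $\omega=g\,dy_1\wedge\dots\wedge dy_n$. Let $P\supseteq k$ be algebraically closed, and let $\psi:R\to P[t]$ be an injective $k$-homomorphism such that
\begin{equation}\label{normalized}
\psi(y_i)=z_i+O(t^{-1})\ \ (i<n),\qquad \psi(y_n)=t+O(t^{-1}),\qquad \deg\psi(g)=0,
\end{equation}
where $z_1,\dots,z_{n-1}\in P$ are algebraically independent over $k$. Let $K$ be the algebraic closure of $k(z)$ in $P$. Then $\psi(R)\subseteq K[t]$, and $\psi^*\omega=c\,dz\wedge dt$ with $c\in K^*$.
\end{lemma}
\begin{proof}
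Extend $\partial_1,\dots,\partial_{n-1}$ to $P$, and let derivations of $P$ act on series coefficientwise. Then the matrix $(\partial_i\psi(y_j))$ is $I+O(t^{-1})$. So $c=\psi^*\omega(\partial_1,\dots,\partial_n)$ has degree $0$. It is a polynomial by Definition \ref{triple}, hence a non-zero constant.

Let $\partial\in\Der_K(P)$. Then $\partial\psi(y_j)=O(t^{-1})$ for all $j$. If we replace any one of the $\partial_i$ by $\partial$ in the expression for $c$, we get a polynomial which is $O(t^{-1})$, hence zero. By Cramer's rule, $\partial\psi(y_j)=0$ for all $j$. As the $y_j$ form a transcendence basis of $F$, we get $\partial\circ\psi=0$. The common kernel of the $K$-derivations of $P$ is $K$, so $\psi(R)\subseteq K[t]$.
\end{proof}

If $\deg\circ\,\psi$ is special, then \eqref{normalized} holds for any of its frames after an affine change of $t$.

\begin{lemma}\label{etale}
A cylinder $C=K[t]$ is \'etale if and only if its type is special. In this case, the restriction map $\Der_k(C,W)\to\Der_k(R,W)$ is bijective for every $C$-module $W$.
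\end{lemma}
\begin{proof}
A cylinder of special type is \'etale by Lemma \ref{descent}. Conversely, let $C$ be \'etale of type $\delta$. Since $K(t)$ is algebraic over $F$, the residue field of $\delta$ has transcendence degree $n-1$, and $\delta(F^*)=q\ZZ$ for some $q\geq1$. Choose $y_1,\dots,y_{n-1}$ of degree $0$ with algebraically independent residues $z_i$, and choose $y_n$ of degree $q$. Then $\det(\partial_iy_j)$ has degree $q-1$, so $\omega=g\,dy_1\wedge\dots\wedge dy_n$ with $\delta(g)=1-q$. Thus $q$ divides $1-q$. Hence $q=1$ and $y$ is a frame.

If $C$ is \'etale, then $\Spec C$ maps into $X^\circ$ by Definition \ref{triple}. So $\Omega_{R/k}\otimes_RC\to\Omega_{C/k}$ is a map of locally free modules of rank $n$ with invertible determinant, and is an isomorphism.
\end{proof}

\begin{lemma}\label{odd}
Let $\delta$ be special. Then $N(\delta)$ is finite. If it is odd, then there are an extension $E/F$ of odd degree and a $k$-homomorphism $c:R\to E[u]$ with $\deg_u\circ\,c=\delta$.
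\end{lemma}
\begin{proof}
Fix a frame $y$, with its function $g$, and an algebraic closure $K$ of $k(z_1,\dots,z_{n-1})$. Fix a finite set of non-zero generators of $R$ containing numerators and denominators of $g$ and of the $y_i$. For $P\supseteq K$ algebraically closed, consider the $k$-homomorphisms $\psi:R\to P[t]$ which satisfy \eqref{normalized} and have $\deg\psi(f)=\delta(f)$ for each chosen generator $f$. They are the $P$-points of a $K$-scheme of finite type. They are injective, since their images have transcendence degree $n$. By Lemma \ref{descent} every $P$-point is a $K$-point, whatever $P$ is, so there are finitely many.

Every cylinder of type $\delta$ is isomorphic, as an $R$-algebra, to $K[t]$ with one of these $\psi$. For a given $\psi$, its image lies in $K_1[t]$ for a finite extension $K_1$ of $k(z)$. The cylinder is then determined by an $F$-embedding of the finite extension $K_1(t)$ into $\bar F$. This proves finiteness, and shows that $\mathrm{Gal}(\bar F/F)$ permutes these cylinders with open stabilizers.

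If $N(\delta)$ is odd, some cylinder $K[t]$ of type $\delta$ is stable under $\mathrm{Gal}(\bar F/E)$ with $[E:F]$ odd. Choose $f_0\in R$ with $\delta(f_0)>0$. View $f\in R$ as a polynomial in $t$, and put
$$c(f)=f\bigl(t+u/f_0'(t)\bigr)\in\bar F[u].$$
This does not depend on the choice of the coordinate $t$, so it lies in $E[u]$.
\end{proof}

\section{Reduction to the Rigidity of a Cone}\label{sec:reduction}

In this section $G$ is a simply connected compact simple group of dimension $n$ with property (R), and $A=\RR[G]$. Let $m$ be as in Definition \ref{defR}, and let $L$ be an $m$-real field over which $G$ has rank one.

\subsection{The cone}

\begin{nothing}\label{cone}
Fix a maximal torus $T$ of $G$. Over $\CC$, fix a set $\Delta$ of simple roots, with maximal unipotent subgroups $U$ and $U^-$, fundamental weights $\varpi_1,\dots,\varpi_\ell$ and longest Weyl group element $w_0$. Put $\rho=\sum\varpi_i$. Then $A_\CC=\bigoplus_\mu A_\mu$, where $\mu$ runs over the dominant weights and $A_\mu=\End(V_\mu)^*$ is the space of matrix coefficients of the simple module $V_\mu$. Let $f_\mu\in A_\mu$ be the function with $f_\mu(u^-\tau u)=\mu(\tau)$ on the big cell $U^-TU=\{f_\rho\neq0\}$.

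Choose a non-trivial cocharacter $\lambda_L$ of $G_L$. Over $\bar L$ it is conjugate to a dominant cocharacter $\lambda$ of $T$. The relative Weyl group of $G_L$ inverts $\lambda_L$, so $-w_0\lambda=\lambda$. Complex conjugation exchanges $A_\mu$ and $A_{-w_0\mu}$. Hence the finite-dimensional space $\bigoplus_{\langle\mu,\lambda\rangle\leq d}A_\mu$ is the complexification of a subspace $A_{\leq d}$ of $A$.

Grade $\CC[U^-\times T\times U]$ by giving a character $\chi$ of $T$ the degree $\langle\chi,\lambda\rangle$. A non-zero element of $A_\mu$, restricted to the big cell, involves only weights of $V_\mu$, and it does involve $\mu$. It follows that the filtration $(A_{\leq d})$ is induced by this grading. So
$$\Rees=\bigoplus_{d\geq0}A_{\leq d}\,s^d\subseteq A[s]\qquad\text{and}\qquad B=\Rees/s\Rees=\operatorname{gr}A$$
are geometrically integral graded $\RR$-algebras with an action of $G\times G$. Since $A_\mu A_{\mu'}\supseteq A_{\mu+\mu'}$, they are finitely generated. Put $\XX=\Spec\Rees$ and $Y=\Spec B$.
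\end{nothing}

\begin{nothing}\label{form}
Let $x_i=f_{\varpi_i}s^{\langle\varpi_i,\lambda\rangle}$ and $x_\rho=x_1\cdots x_\ell$. By \ref{cone},
$$\Rees_\CC[x_\rho^{-1}]=\CC[U^-\times U][x_1^{\pm1},\dots,x_\ell^{\pm1},s].$$
Let $\XX^\circ$ be the union of the $G\times G$-translates of $\{x_\rho\neq0\}$. It is defined over $\RR$, it contains $\{s\neq0\}$, and it is smooth over $\Spec\RR[s]$. Put $Y^\circ=Y\cap\XX^\circ$.

Let $\omega_G$ be a real bi-invariant volume form on $G$, and let $\omega=s^{2\langle\rho,\lambda\rangle}\omega_G$. Up to a constant, the usual expression of $\omega_G$ on the big cell gives
\begin{equation}\label{haar}
\omega=x_\rho^2\;du^-\wedge\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_\ell}{x_\ell}\wedge du,
\end{equation}
where $du^-$ and $du$ are invariant volume forms on $U^-$ and $U$. Hence $\omega$ is a homogeneous $G\times G$-invariant generator of $\Omega^n_{\XX^\circ/\RR[s]}$. Let $\omega_0$ be its restriction to $Y^\circ$.
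\end{nothing}

\begin{lemma}\label{Ytriple}
$(B,Y^\circ,\omega_0)$ is a volume triple.
\end{lemma}
\begin{proof}
Let $\psi:B\to P[t]$ be injective. After choosing $\CC\subseteq P$, it extends to an injection of the domain $B_\CC$. Fix $a\in P$ and let $v=\operatorname{ord}_{t=a}\circ\,\psi$. Let $W_i\subseteq B_\CC$ be the span of the translates of $x_i$. After translating $\psi$ by a general element of $(G\times G)(\CC)$, we have $v(x_i)=\min v(W_i)$ for all $i$.

The algebra $\CC[U^-\times U]$ is generated by elements of the form $f/x_i$ with $f\in W_i$. So the pull-backs of $du^-$ and $du$ are regular at $a$. The pull-back of $\bigwedge dx_i/x_i$ has at most a simple pole at $a$. If $v(x_\rho)>0$, then \eqref{haar} shows that $\psi^*\omega_0$ vanishes at $a$. If $v(x_\rho)=0$, then $a$ maps into $Y^\circ$, where $\omega_0$ is regular.
\end{proof}

\begin{proposition}\label{points}
\begin{enumerate}[\rm(a)]
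\item $Y\setminus Y^\circ$ has codimension at least $3$ in $Y$.
\item Let $E$ be an extension of $\Frac B$ of odd degree. Then every $E$-point of $Y$ other than the vertex lies in $Y^\circ$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $P\supseteq\CC$ be algebraically closed. Since $B_\CC\cong\bigoplus A_\mu$, a point $y\in Y(P)$ is given by endomorphisms $y_\mu$ of the spaces $V_\mu\otimes P$. It is the limit of an arc in $\XX$ given by $s=\epsilon^a$, with $a>0$, and an element $g\in G(P((\epsilon)))$. By the Cartan decomposition, $g=g_1\eta(\epsilon^{-1})g_2$ with $g_i\in G(P[[\epsilon]])$ and $\eta$ a dominant cocharacter. So, up to the action of $G\times G$,
$$y_\mu=\lim_{\epsilon\to0}\epsilon^{a\langle\mu,\lambda\rangle}\eta(\epsilon^{-1}).$$
The existence of these limits means that $\gamma=a\lambda-\eta$ equals $\sum_{\alpha\in J}c_\alpha\alpha^\vee$ for some $J\subseteq\Delta$ and some $c_\alpha>0$. If $\mu$ is orthogonal to $J$, then $y_\mu$ is the projector onto the eigenspace of $\eta$ of highest weight. Otherwise $y_\mu=0$. In particular $y\in Y^\circ$ if and only if $J=\emptyset$, and $y$ is the vertex if and only if $J=\Delta$.

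Let $I=\{\beta\in\Delta\setminus J:\langle\beta,\eta\rangle=0\}$. If $\beta\notin J$ is adjacent to $J$, then $\langle\beta,\eta\rangle\geq-\langle\beta,\gamma\rangle>0$. So $I$ is orthogonal to $J$. Let $Q=MU_Q$ be the standard parabolic subgroup whose Levi factor $M$ has simple roots $I\cup J$. Let $M_J$ be the normal semisimple subgroup of $M$ with simple roots $J$.

For $\mu$ orthogonal to $J$, the image of $y_\mu$ is generated by the highest weight vector under the centralizer of $\eta$. The simple roots of this centralizer contain $I$ and lie in $I\cup J$, and $M_J$ fixes the highest weight vector. So the image of $y_\mu$ is the simple $M$-module $V_\mu^{U_Q}$, on which $M_J$ acts trivially.

It follows that the stabilizer of $y$ in $G\times G$ contains $U_Q\times U_Q^-$, $M_J\times1$ and the diagonal of $M\times M$. Hence the orbit of $y$ has dimension at most $n-\dim M_J$. This orbit depends only on $(I,J)$, which proves (a).

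We prove (b). The arc $s=\epsilon$, $g=\lambda_L(\epsilon^{-1})$ gives an $L$-point of $Y^\circ$. By \ref{quadratic}, the fields $\Frac B$ and $E$ are $m$-real, so $G$ has rank at most one over $E$. Therefore all proper parabolic $E$-subgroups of $G$ are conjugate \cite{BorelTits}.

For $y\in Y(E)$ and $P=\bar E$, let $Q_y$ be the common stabilizer of the images of the $y_\mu$. It is parabolic by the above description. It is defined over $E$, because it is the stabilizer, under left translation, of the ideal of the right orbit $yG$.

If $y\in Y^\circ(E)$, for instance the generic point, then the image of $y_\rho$ is a translate of the highest eigenspace of $\lambda$ in $V_\rho$. So $Q_y$ is conjugate to a standard parabolic subgroup whose Levi factor has no simple root $\alpha$ with $\langle\alpha,\lambda\rangle>0$. In particular it is proper.

Suppose now that some $y\in Y(E)$ has $\emptyset\neq J\neq\Delta$. Take $\mu\neq0$ orthogonal to $J$. The group $M_J$ acts trivially on $V_\mu^{U_Q}$ but not on $V_\mu$, so $Q_y$ is proper. It is conjugate to a standard parabolic subgroup containing $M_J$. Since $\gamma\neq0$ is a positive combination of the coroots in $J$, some $\alpha\in J$ has $\langle\alpha,\gamma\rangle>0$. Then
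$$a\langle\alpha,\lambda\rangle=\langle\alpha,\gamma\rangle+\langle\alpha,\eta\rangle>0.$$
We have found two non-conjugate proper parabolic $E$-subgroups, a contradiction.
\end{proof}

\subsection{From rigidity to isometries}

\begin{proposition}\label{reduction}
If $B$ is rigid, then every polynomial automorphism of $G$, or of a quotient of $G$ by a central subgroup, is an isometry.
\end{proposition}
\begin{proof}
Let $\xi\neq0$ be a locally finite derivation of $A$. Since $B$ is finitely generated, there is a least integer $e$ with $\xi(A_{\leq d})\subseteq A_{\leq d+e}$ for all $d$. Then $\xi$ induces a non-zero derivation of $B$ of degree $e$. If $e>0$, this derivation is locally nilpotent, because for each $f\in A$ the elements $\xi^j(f)$ have bounded degree. Hence $e\leq0$.

Let $\mathcal{A}$ be the group of automorphisms of $A$ preserving the filtration. For large $d$ it is a closed subgroup of $\mathrm{GL}(A_{\leq d})$. It preserves the supremum norm on $G(\RR)$, so it is a compact Lie group. It therefore preserves a Riemannian metric $\beta$ on $G(\RR)$. This metric is bi-invariant, since $\mathcal{A}$ contains the translations.

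Let $\varphi$ be a polynomial automorphism. It conjugates left and right invariant vector fields to locally finite derivations. By the first paragraph, it conjugates all translations into $\mathcal{A}$. So $\varphi^*\beta$ is bi-invariant, hence a constant multiple of $\beta$. Comparing volumes gives $\varphi^*\beta=\beta$.

Finally, $G(\CC)$ is simply connected, so a finite \'etale cover of $G$ with a real point has a section over $\RR$. Hence a polynomial automorphism of a central quotient of $G$ lifts to one of $G$.
\end{proof}

\section{The Parity Theorem}\label{sec:parity}

\subsection{Statement}

\begin{nothing}\label{setup}
In this section $\Rees$ is any finitely generated $\NN$-graded $\RR$-domain of dimension $n+1$ with $\Rees_0=\RR$, and $s\in\Rees_1$ is a prime element. Put
$$B=\Rees/s\Rees,\qquad Y=\Spec B,\qquad F=\Frac B,\qquad \tilde R=\Rees\otimes_{\RR[s]}\RR(s).$$
Let $\XX^\circ\subseteq\Spec\Rees$ be a $\mathbb{G}_m$-stable open set which contains $\{s\neq0\}$, meets $Y$, and is smooth over $\RR[s]$. Let $\omega$ be a homogeneous generator of $\Omega^n_{\XX^\circ/\RR[s]}$, with restriction $\omega_0$ to $Y^\circ=Y\cap\XX^\circ$. Note that $(\tilde R,\Spec\tilde R,\omega)$ is a volume triple over $\RR(s)$.
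\end{nothing}

\begin{theorem}\label{parity}
Assume the following.
\begin{enumerate}[\rm(i)]
\item $\Frac\Rees$ is formally real, and for every formally real field $E\supseteq\RR(s)$, every $\RR(s)$-homomorphism $\tilde R\to E[u]$ has image in $E$.
\item $(B,Y^\circ,\omega_0)$ is a volume triple, and $Y\setminus Y^\circ$ has codimension at least $2$ in $Y$.
\item For every extension $E/F$ of odd degree, every $E$-point of $Y$ other than the vertex lies in $Y^\circ$.
\end{enumerate}
Then $N(\delta)$ is even for every special degree function $\delta$ on $B$, and $B$ is rigid.
\end{theorem}

We assume (i)--(iii) for the rest of the section. By (i), \ref{quadratic}(a) and Lemma \ref{odd},
\begin{equation}\label{evenup}
N(\td)\text{ is even for every special degree function $\td$ on $\tilde R$.}
\end{equation}

\subsection{Reduction and lifting of cylinders}

\begin{nothing}\label{admissible}
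Let $\Omega$ be an algebraic closure of $\Frac\Rees$, and fix compatible roots $s^{1/e}\in\Omega$. Extend the $s$-adic valuation to $\Omega$, with valuation ring $\mathcal{O}$. Its residue field is an algebraic closure $\bar F$ of $F$. Cylinders of $\tilde R$ are taken in $\Omega$, and cylinders of $B$ in $\bar F$.

Let $E\subseteq\Omega$ be a field containing $\RR$ and the roots of $s$. Let $K\subseteq\bar F$ be a field containing the residue field of $E$. Call an $\RR$-embedding $E\to\Pui{K}$ \textit{admissible} if it preserves the valuation, fixes the roots of $s$, and induces the inclusion of residue fields. Suppose that $E$ is algebraic over $\RR(s,y_1,\dots,y_j)$, where the $y_i\in E\cap\mathcal{O}$ have algebraically independent residues. Then, for any lifts of these residues to $\Pui{K}$, there is a unique admissible embedding sending the $y_i$ to these lifts. This follows from Hensel's lemma: the residue characteristic is zero, and no ramification remains once the roots of $s$ have been adjoined.
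\end{nothing}

\begin{lemma}\label{red}
If $\tilde C$ is an \'etale cylinder of $\tilde R$, then the image of $\tilde C\cap\mathcal{O}$ in $\bar F$ is an \'etale cylinder of $B$. We call it the \emph{reduction} of $\tilde C$.
\end{lemma}
\begin{proof}
Write $\tilde C=\tilde K[t]$. The residue field $K$ of $\tilde K$ is algebraically closed, of transcendence degree at most $n-1$ over $\RR$. The residue field of $\tilde K(t)$ has transcendence degree $n$. Factoring rational functions into linear factors, we find a polynomial of degree one whose residue is transcendental over $K$. We take it as the coordinate $t$. The valuation on $\tilde K[t]$ is then the Gauss valuation, so the image of $\tilde C\cap\mathcal{O}$ is $K[\bar t]$. This ring contains $B$.

Lift a transcendence basis $\bar z$ of $K/\RR$ to a transcendence basis $z$ of $\tilde K/\RR(s)$. Consider the admissible embedding $\Omega\to\Pui{\bar F}$ with $z\mapsto\bar z$ and $t\mapsto\bar t$. Under it the $\partial_i$ act coefficientwise, so they commute with reduction. Thus $\omega_0(\partial_1,\dots,\partial_n)$ is the residue of $\omega(\partial_1,\dots,\partial_n)\in\tilde K$, and it lies in $K$.
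\end{proof}

\begin{nothing}\label{groups}
Let $C=K[t]$ be an \'etale cylinder of $B$. Write $\pi=s^{1/e}$, where $e$ is replaced by a multiple whenever necessary. A \textit{lift} of $C$ is an $\RR[s]$-homomorphism $\psi:\Rees\to K[[\pi]][t]$ which induces the inclusion $B\subseteq K[t]$ modulo $\pi$. A lift is injective. Its \textit{type} is the degree function $\deg_t\circ\,\psi$ on $\tilde R$.

Two groups act on $\LL=K[[\pi]]((t^{-1}))$, and both preserve degrees.
\begin{itemize}
\item $\Gamma$ is the group of $\RR[\pi]$-automorphisms of $K[[\pi]][t]$ which preserve $K[[\pi]]$, are the identity modulo $\pi$, and send $t$ to a polynomial of degree one.
\item $\Sigma$ is the group of $\RR[\pi]$-automorphisms of $K[[\pi,t^{-1}]]$ which preserve all leading terms.
\end{itemize}
The group $\Gamma$ normalizes $\Sigma$, and it permutes the lifts of a given type. Let $z$ be a transcendence basis of $K/\RR$. By Hensel's lemma, $\Gamma$ acts transitively on the tuples $(z_1',\dots,z_{n-1}',\alpha t+\beta)$ with $z_i',\alpha,\beta\in K[[\pi]]$ which reduce to $(z,t)$ modulo $\pi$. Likewise,
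\begin{equation}\label{simply}
\Sigma\text{ acts simply transitively on the tuples in $\LL^n$ with leading terms $(z,t)$,}
\end{equation}
and the same holds modulo $\pi$.
\end{nothing}

\begin{lemma}\label{orbits}
Let $\td$ be a special degree function on $\tilde R$. The cylinders of type $\td$ with reduction $C$ are in bijection with the $\Gamma$-orbits of lifts of $C$ of type $\td$.
\end{lemma}
\begin{proof}
Put $P=\Pui{K}$, and regard $P[t]$ as a subring of $\Pui{\bar F}$. By \ref{admissible}, a lift $\psi$ of type $\td$ extends uniquely to an admissible embedding $\iota_\psi:\Omega\to\Pui{\bar F}$. Put $\tilde C_\psi=\iota_\psi^{-1}(P[t])$.

By Lemma \ref{descent}, $\psi(\tilde R)\subseteq K'[t']$, where $t'$ is a coordinate of $P[t]$ and $K'\subseteq P$ is algebraically closed of transcendence degree $n-1$ over $\RR(s)$. The field $K'(t')$ is algebraic over $\psi(\Frac\Rees)$ and algebraically closed in $P(t)$. So $\iota_\psi(\tilde C_\psi)=K'[t']$, and $\tilde C_\psi$ is a cylinder of type $\td$. Its reduction is contained in $K[t]$. The field of constants of this reduction is algebraically closed of transcendence degree $n-1$, so it is $K$, and its coordinate has degree one in $t$. Thus the reduction is $C$.

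An element $h\in\Gamma$ extends to an automorphism of $\Pui{\bar F}$ which preserves $P[t]$ and the valuation, fixes the roots of $s$, and is trivial on the residue field. Hence $\iota_{h\psi}=h\iota_\psi$ and $\tilde C_{h\psi}=\tilde C_\psi$.

Conversely, let $\tilde C=\tilde K[\tilde t]$ have type $\td$ and reduction $C$, with $\tilde t$ reducing to $t$. Consider the embeddings $\tilde C\to P[t]$ which are admissible on $\tilde K$ and send $\tilde t$ to a polynomial of degree one reducing to $t$. By \ref{admissible} they exist and form a single $\Gamma$-orbit. Each of them restricts to a lift $\psi$ of type $\td$ and is the restriction of $\iota_\psi$. So $\tilde C\subseteq\tilde C_\psi$, and equality holds for the same reason as above. On the other hand, if $\tilde C_\psi=\tilde C$, then $\iota_\psi|_{\tilde C}$ is one of these embeddings. So the fibre of $\psi\mapsto\tilde C_\psi$ over $\tilde C$ is exactly one orbit.
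\end{proof}

\subsection{A degeneration formula}

\begin{lemma}\label{patching}
Let $C=K[t]$ be an \'etale cylinder of $B$. Let $\chi:\Rees\to\LL$ be an $\RR[s]$-homomorphism which induces the inclusion $B\subseteq K[t]$ modulo $\pi$. Then the orbit $\Sigma\chi$ contains a lift of $C$. Any two lifts of $C$ in this orbit differ by a translation $t\mapsto t+\beta$ with $\beta\in\pi K[[\pi]]$.
\end{lemma}
\begin{proof}
Let $W=K((t^{-1}))/K[t]$. By Lemma \ref{etale}, every $\RR$-derivation $B\to W$ can be written uniquely as $\sum u_i\partial_i$ with $u_i\in t^{-1}K[[t^{-1}]]$.

Suppose that $\chi$ takes polynomial values modulo $\pi^j$, where $j\geq1$. Then the coefficient of $\pi^j$ in $\chi$ induces a derivation $B\to W$, say $\sum u_i\partial_i$. Define $\sigma\in\Sigma$ by $z_i\mapsto z_i-\pi^ju_i$ and $t\mapsto t-\pi^ju_n$. Then $\sigma\equiv\mathrm{id}-\pi^j\sum u_i\partial_i$ modulo $\pi^{j+1}$. So $\sigma\chi$ takes polynomial values modulo $\pi^{j+1}$. The product of these successive corrections converges in $\Sigma$. Since $\Sigma$ preserves degrees, the limit takes values in $K[[\pi]][t]$ and is a lift.

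Now let $\psi$ and $\sigma\psi$ be lifts of $C$, with $\sigma\in\Sigma$. Modulo $\pi$, the automorphism $\sigma$ fixes $F$, and so it fixes a frame. We may take the leading terms of this frame as $(z,t)$. Then \eqref{simply} shows that $\sigma\equiv\mathrm{id}$ modulo $\pi$. After composing $\sigma$ with a translation as in the statement, we may assume that $\sigma(t)=t+O(t^{-1})$. If $\sigma\neq\mathrm{id}$, then for some $j\geq1$
$$\sigma\equiv\mathrm{id}+\pi^j\sum u_i\partial_i \pmod{\pi^{j+1}},$$
with $u_i\in t^{-1}K[[t^{-1}]]$ not all zero. As $\sigma\psi-\psi$ takes polynomial values, $\sum u_i\partial_i$ induces the zero map $B\to W$. This contradicts the uniqueness in the first paragraph.
\end{proof}

\begin{proposition}\label{formula}
Let $\td$ be a special degree function on $\tilde R$, and let $C$ be an \'etale cylinder of $B$, of type $\delta$. The number of cylinders of type $\td$ with reduction $C$ depends only on $\td$ and $\delta$. Denoting it by $\nu(\td,\delta)$, we have
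$$N(\td)=\sum_{\delta}\nu(\td,\delta)\,N(\delta),$$
where $\delta$ runs over the types of the \'etale cylinders of $B$.
\end{proposition}
\begin{proof}
Let $C'$ and $C''$ be cylinders of type $\delta$, and let $y$ be a frame for $\delta$. The two fields of constants are algebraic closures of the residue field $\kappa$ of $\delta$. Identify them over $\kappa$, and in each cylinder choose the coordinate so that $y_n$ has leading term $t$. The two cylinders then become two embeddings $c',c'':B\to K[t]$. They induce the same map $\kappa\to K$, and both $c'(y)$ and $c''(y)$ have leading terms $(z,t)$.

By \eqref{simply}, there is an automorphism $\gamma$ of $K((t^{-1}))$ which preserves leading terms and satisfies $\gamma c'(y)=c''(y)$. The completion of $F$ at $\delta$ is a finite unramified extension of the completion of $\RR(y)$. The maps $\gamma c'$ and $c''$ agree on $\RR(y)$ and induce the same map on $\kappa$. Hence $\gamma c'=c''$.

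Regard $\gamma$ as an element of $\Sigma$. If $\psi'$ is a lift of $c'$, then $\gamma\psi'$ reduces to $c''$. By Lemma \ref{patching}, the orbit $\Sigma\psi'$ contains a lift $\psi''$ of $c''$, unique up to a translation in $\Gamma$. It has the same type as $\psi'$. Since $\Gamma$ normalizes $\Sigma$, the orbit $\Gamma\psi''$ depends only on $\Gamma\psi'$. Exchanging the roles of $c'$ and $c''$ gives the inverse map on orbits. The first assertion now follows from Lemma \ref{orbits}, and the formula follows from Lemma \ref{red}.
\end{proof}

\subsection{Proof of the parity theorem}

\begin{nothing}\label{order}
Let $\delta$ be the type of an \'etale cylinder of $B$, and write $|b|$ for the degree of a homogeneous element $b$ in the grading. Let $r(\delta)>0$ be the least number such that $\delta(b)\leq r(\delta)|b|$ for all homogeneous $b\in B$. Let $\pp_\delta$ be the ideal spanned by the homogeneous $b$ for which the inequality is strict. We write $\delta'\prec\delta$ if one of the following holds:
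\begin{enumerate}[\rm(1)]
\item $r(\delta')<r(\delta)$;
\item $r(\delta')=r(\delta)$ and $\pp_{\delta'}\supsetneq\pp_\delta$;
\item $r(\delta')=r(\delta)$, $\pp_{\delta'}=\pp_\delta$, $\delta'\leq\delta$ on $B$, and $\delta'\neq\delta$.
\end{enumerate}
There is no infinite descending chain for $\prec$. Indeed, $r(\delta)$ can be computed on a fixed finite set of generators, so it lies in a discrete set. The ring $B$ is Noetherian, which deals with (2). For (3), fix $r$ and consider the scheme of finite type which parametrizes the homomorphisms $\psi:B\to P[t]$, for fields $P\supseteq\RR$, such that $\deg\psi(b)\leq r|b|$ for homogeneous $b$. The conditions $\deg\psi(b)\leq\delta(b)$, for all $b\in B$, define a closed subset $Z_\delta$. In case (3) we have $Z_{\delta'}\subsetneq Z_\delta$, because a cylinder of type $\delta$ gives a point of $Z_\delta\setminus Z_{\delta'}$.
\end{nothing}

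\begin{proposition}\label{triangular}
Let $\delta$ be a special degree function on $B$ with $N(\delta)$ odd. There is a special degree function $\td$ on $\tilde R$ such that
\begin{enumerate}[\rm(a)]
\item $\nu(\td,\delta)=1$;
\item if $\nu(\td,\delta')\neq0$ and $\delta'\neq\delta$, then $\delta'\prec\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $r=r(\delta)$, and let $c:B\to E[u]$ be given by Lemma \ref{odd}. Send a homogeneous element $b$ to the coefficient of $u^{r|b|}$ in $c(b)$, which is taken to be zero if $r|b|\notin\ZZ$. This defines an $E$-point of $Y$ at which $b$ vanishes if and only if $b\in\pp_\delta$. It is not the vertex, so it lies in $Y^\circ$ by (iii). Hence there is a homogeneous $h\in B\setminus\pp_\delta$ with $\Spec B_h\subseteq Y^\circ$. Let $\tilde h\in\Rees$ be a homogeneous lift of $h$.

\medskip\noindent\textit{Construction of $\td$.}
Since $B_h$ is smooth, its graded infinitesimal deformations are trivial. So there are compatible graded $\RR[s]$-isomorphisms $\Rees_{\tilde h}/(s^j)\cong B_h[s]/(s^j)$ lifting the identity of $B_h$. They give an injective homomorphism
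$$\theta=\sum_{j\geq0}\theta_js^j:\Rees_{\tilde h}\to B_h[[s]],$$
where $\theta_j$ lowers the grading by $j$.

Fix a cylinder $C=K[t]$ of type $\delta$, and view $B_h$ inside $K((t^{-1}))$. As $\delta(h)=r|h|$, we have $\delta(b)\leq r|b|$ for all homogeneous $b\in B_h$. So, for homogeneous $f\in\Rees_{\tilde h}$,
\begin{equation}\label{decay}
\delta(\theta_jf)\leq r(|f|-j).
\end{equation}
In particular $\theta$ takes values in $\LL$. Put $\td=\deg_t\circ\,\theta$. By Lemma \ref{patching}, the orbit $\Sigma\theta$ contains a lift of $C$. Its type is $\td$, so $\td$ is a degree function on $\tilde R$. Since $\theta$ is surjective modulo every power of $s$, inequality \eqref{decay} also gives the following:
\begin{equation}\label{approx}
\begin{gathered}
\text{for all $b\in B$ and $q\in\NN$ there is $f\in\Rees_{\tilde h}$}\\
\text{with $f\equiv b \bmod s$ and $\theta(f)=b+O(t^{-q})$.}
\end{gathered}
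\end{equation}

\noindent\textit{The function $\td$ is special.}
Choose a frame $y$ for $\delta$ and coordinates $(z,t)$ on $C$ with $y=(z,t)+O(t^{-1})$. Apply \eqref{approx}, with $q$ large, to numerators and denominators of the $y_i$. We obtain fractions $\tilde y_i$ lifting the $y_i$ such that $\theta(\tilde y)=(z,t)+O(t^{-1})$. The $z_i$ are algebraically independent over $\RR(s)$. Write $\omega=\tilde g\,d\tilde y_1\wedge\dots\wedge d\tilde y_n$.

As $\omega$ is homogeneous, $\theta^*\omega=(1+\sum_{j\geq1}b_js^j)\,\omega_0$ with $b_j\in B_h$ homogeneous and $|b_j|=-j$. The factor in parentheses is $1+O(t^{-1})$. Evaluating on $(\partial_1,\dots,\partial_n)$ and using that $C$ is \'etale, we find that $\theta(\tilde g)$ has degree $0$. So $\tilde y$ is a frame for $\td$.

\medskip\noindent\textit{Proof of} (a).
Let $\psi$ be any lift of $C$ of type $\td$. Then $\psi(\tilde h)$ has the same degree as its reduction $h$. So its leading coefficient is a unit of $K[[\pi]]$, and $\psi$ extends to a map $\Rees_{\tilde h}\to\LL$. For the same reason, the numerators and denominators of the $\tilde y_i$ are sent to series with unit leading coefficients. Hence $\psi(\tilde y)$ lies in $\LL^n$, and its leading terms reduce to $(z,t)$ modulo $\pi$. Acting by $\Gamma$, we may assume that they are equal to $(z,t)$.

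By \eqref{simply}, there is $\sigma\in\Sigma$ with $\sigma\theta(\tilde y)=\psi(\tilde y)$. Modulo $\pi$ it fixes $y$, so $\sigma\equiv\mathrm{id}$ modulo $\pi$. Suppose that $\sigma\theta$ and $\psi$ agree modulo $\pi^j$, with $j\geq1$. The coefficient of $\pi^j$ in their difference gives an $\RR$-derivation $F\to K((t^{-1}))$. It kills the $y_i$, so it is zero. By induction $\psi=\sigma\theta$. By Lemma \ref{patching}, the lifts of $C$ of type $\td$ thus form a single $\Gamma$-orbit, and Lemma \ref{orbits} gives (a).

\medskip\noindent\textit{Proof of} (b).
If $\nu(\td,\delta')\neq0$, then a cylinder of type $\delta'$ has a lift of type $\td$. Therefore
\begin{equation}\label{drop}
\delta'(f\bmod s)\leq\td(f)\quad\text{for all }f\in\Rees.
\end{equation}
Together with \eqref{decay}, this gives $\delta'(b)\leq\max\{\delta(b),\,r(|b|-1)\}$ for homogeneous $b\in B$. So $r(\delta')\leq r$, and in case of equality $\pp_{\delta'}\supseteq\pp_\delta$. Suppose that $r(\delta')=r$ and $\pp_{\delta'}=\pp_\delta$. Then $\delta'(h)=r|h|=\td(\tilde h)$, so \eqref{drop} holds on all of $\Rees_{\tilde h}$. By \eqref{approx}, $\delta'\leq\delta$ on $B$. In every case $\delta'\prec\delta$.
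\end{proof}

\begin{proof}[Proof of Theorem \ref{parity}]
Suppose that $N(\delta)$ is odd for some special $\delta$. Choose such a $\delta$ minimal for $\prec$, and let $\td$ be given by Proposition \ref{triangular}. By Proposition \ref{formula},
$$N(\td)=N(\delta)+\sum_{\delta'\prec\delta}\nu(\td,\delta')N(\delta').$$
By minimality the right hand side is odd. This contradicts \eqref{evenup}.

Now suppose that $B$ has a non-zero locally nilpotent derivation $D$. Let $K_0[t]$ be as in \ref{lnd}, and let $K$ be the algebraic closure of $K_0$ in $\bar F$. The closed points of $\Spec K_0[t]$ are points of codimension one of $Y$, so they lie in $Y^\circ$ by (ii). Hence $\omega_0$ generates $\Omega^n_{K_0[t]/\RR}$, and the cylinder $K[t]$ is \'etale. Let $\delta$ be its type.

Let $K'[t']$ be any cylinder of type $\delta$. The non-zero elements of $\ker D$ have degree $0$, so they lie in $K'$. Thus $K'=K$. The element $t\in B$ has degree $1$, so $K'[t']=K[t]$. Therefore $N(\delta)=1$, a contradiction.
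\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{The groups in the list}

\begin{theorem}\label{rigidgroups}
Every polynomial automorphism of a compact simple group with property {\rm(R)} is an isometry.
\end{theorem}
\begin{proof}
Let $G$ be the simply connected cover. By Proposition \ref{reduction}, it suffices to check the assumptions of Theorem \ref{parity} for the data of \ref{cone} and \ref{form}. The field $\Frac\Rees=\RR(G)(s)$ is formally real by \ref{quadratic}(b). The ring $\tilde R=\RR[G]\otimes\RR(s)$ is generated by the entries of an orthogonal matrix. Over a formally real field, polynomials whose squares have constant sum are constant. This gives (i). Assumptions (ii) and (iii) follow from Lemma \ref{Ytriple} and Proposition \ref{points}.
\end{proof}

\subsection{Polynomial maps between spheres}

\begin{nothing}\label{sim}
For a commutative ring $\Lambda$, let $\Sim_q$ be the set of $\mu\in\Lambda$ such that $SS^{\mathsf T}=S^{\mathsf T}S=\mu I$ for some $q\times q$ matrix $S$ over $\Lambda$. It contains the squares, it is closed under products, and $\Sim_q\subseteq\Sim_{jq}$ for all $j\geq1$. Moreover $c^2+\Sim_q\subseteq\Sim_{2q}$ for every $c\in\Lambda$. To see this, use the matrix
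$$\begin{pmatrix}S&cI\\-cI&S^{\mathsf T}\end{pmatrix},$$
which is a case of Pfister's doubling that needs no denominators.
\end{nothing}

\begin{proposition}\label{spheres}
If $n\geq3$ is not a power of $2$, there is a non-constant polynomial map $S^n\to S^{n-1}$.
\end{proposition}
\begin{proof}
Index the coordinates of $\RR^{n+1}$ by $0,\dots,n$. Let $I$ be a non-empty proper subset of $\{1,\dots,n\}$. Write a point as $(c,v,w)$, where $c$ is the coordinate of index $0$ and $v$ consists of the coordinates in $I$. With $\alpha=\|v\|^2$, define
$$\Phi_I(c,v,w)=\bigl(1-8\alpha c^2,\ 4c(1-2\alpha)v,\ 8c\alpha w\bigr).$$
The identity
$$(1-8\alpha c^2)^2+16c^2(1-2\alpha)^2\alpha+64c^2\alpha^2(1-\alpha-c^2)=1$$
shows that $\Phi_I$ maps $S^n$ to itself. It preserves the lines spanned by $v$ and $w$. It transforms $(c,\alpha)$ into $(1-8\alpha c^2,\,16\alpha c^2(1-2\alpha)^2)$, and these two functions are algebraically independent. So $\Phi_I$ is dominant.

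Let $\Psi:S^n\to S^n$ be a dominant polynomial map, and take $\Lambda=\RR[S^n]$. Call a set $I\subseteq\{1,\dots,n\}$ with $q$ elements \textit{good} for $\Psi$ if $\sum_{i\in I}\Psi_i^2\in\Sim_q$. Singletons are good. Let $I$ and $I'$ be disjoint good sets with $q$ elements, with sums of squares $\alpha$ and $\beta$, and put $c=\Psi_0$. For the map $\Phi_I\circ\Psi$, the sum of squares over $I\cup I'$ is
$$16c^2\alpha\bigl((1-2\alpha)^2+4\alpha\beta\bigr),$$
which lies in $\Sim_{2q}$ by \ref{sim}. Good sets disjoint from $I$ remain good, since their sums are multiplied by a square. So, starting from the identity and merging sets in pairs, we can make any set of $2^j$ indices good for some dominant $\Psi$.

Write $n=2^j(2l+1)$ with $l\geq1$. We obtain a dominant map $\Psi=(c,v,w)$, where $v$ has $2^j$ components, $w$ has $2^{j+1}l$ components, and $\|v\|^2\in\Sim_{2^j}$. The function $\mu=c^2+\|v\|^2$ is non-constant and lies in $\Sim_{2^{j+1}l}$. Let $S$ be a corresponding matrix. Since $\|Sw\|^2=\mu(1-\mu)$, the Hopf construction $(2\mu-1,\,2Sw)$ is a non-constant map to $S^{n-2^j}\subseteq S^{n-1}$.
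\end{proof}

\begin{lemma}\label{compose}
Let $f:S^p\to S^q$ and $f':S^q\to Z$ be non-constant continuous maps, with $p,q\geq1$. Then $f'\circ R\circ f$ is non-constant for some $R\in\mathrm{O}(q+1)$.
\end{lemma}
\begin{proof}
The image of $f$ is connected, so it contains pairs of points at every sufficiently small distance. If every $f'\circ R\circ f$ were constant, then $f'$ would be locally constant.
\end{proof}

\subsection{The remaining groups}

\begin{proposition}\label{flexible}
Let $G$ be $G_2$, or one of the simple groups $\Spin(n)$, $\SU(n)$, $\Sp(n)$ where $n\geq2$ and $n-1$ is not a power of $2$. Then every central quotient of $G$ has a polynomial automorphism which fixes the identity and is not an isometry.
\end{proposition}
\begin{proof}
The group $G$ acts linearly and transitively on a sphere $S^p$, with finite kernel. Let $H$ be the stabilizer of a point $e$, and define $q$ by the following table.
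$$\begin{array}{c|cccc}
G&\Spin(n)&\SU(n)&\Sp(n)&G_2\\\hline
H&\Spin(n-1)&\SU(n-1)&\Sp(n-1)&\SU(3)\\
p&n-1&2n-1&4n-1&6\\
q&n-2&2n-3&4n-5&5
\end{array}$$
We have the following non-constant polynomial maps.
\begin{itemize}
\item The map $S^p\to S^p$, $x\mapsto\sigma_x(e)$, where $\sigma_x$ is the reflection in the real, complex or quaternionic hyperplane orthogonal to $x$. It is invariant under the centre of $G$, which acts by scalars.
\item Maps $S^j\to S^{j-1}$ for $q<j\leq p$. They exist by Proposition \ref{spheres}, since no such $j$ is a power of $2$.
\item A map $S^q\to H$. Fix $v_0\in S^q$. We take the Clifford product $v\mapsto vv_0$ in the spin case, and $v\mapsto\sigma_v\sigma_{v_0}$ otherwise.
\end{itemize}
By Lemma \ref{compose}, we get a non-constant polynomial map $f:S^p\to H$ which is invariant under the centre of $G$. Multiplying by a constant, we may assume that $f(e)=1$. Put
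$$\varphi(g)=g\,f(ge).$$
Since $\varphi(g)e=ge$, the map $g\mapsto g\,f(ge)^{-1}$ is inverse to $\varphi$. So $\varphi$ is a polynomial automorphism. It descends to every central quotient, and it fixes $H$ pointwise.

Suppose that $\varphi$ is an isometry. As $H$ is not abelian, \eqref{isometries} shows that $\varphi$ is a group automorphism. Then, for all $g$ and $g'$,
$$\varphi(g)g'e=\varphi(g)\varphi(g')e=\varphi(gg')e=gg'e.$$
So $f(ge)=g^{-1}\varphi(g)$ lies in the finite kernel of the action on $S^p$. This makes $f$ constant, a contradiction. Being an isometry is a local condition, so the induced maps on the quotients are not isometries either.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The listed groups are covered by Lemma \ref{listR} and Theorem \ref{rigidgroups}. Every other compact simple group which is not of type $E$ is covered by Proposition \ref{flexible}.
\end{proof}

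\begin{proof}[Proof of the Corollary]
If $G$ is not in the list, transport the group law by the automorphism of Proposition \ref{flexible}. This map is neither an automorphism nor an anti-automorphism of the group, so we obtain a third law.

Suppose that $G$ is in the list, and let $G'$ be the same variety with another group law and the same identity. Then $G'$ is a compact connected Lie group with $\pi_1$ finite and $\pi_3\cong\ZZ$, so it is simple. By the Main Theorem, its left translations are isometries of $G$. By \eqref{isometries}, its Lie algebra $\mathfrak{g}'$ thus embeds in $\mathfrak{g}\oplus\mathfrak{g}$, and each projection $\mathfrak{g}'\to\mathfrak{g}$ is zero or bijective.

If both are bijective, then $\mathfrak{g}'$ is the graph of an automorphism of $\mathfrak{g}$. An automorphism of a semisimple Lie algebra has a non-zero fixed vector. This gives a non-zero vector field in $\mathfrak{g}'$ which vanishes at the identity, whereas $G'$ acts freely. So $\mathfrak{g}'$ is one of the two factors. The left translations of $G'$ are then the left or the right translations of $G$, which proves the claim.
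\end{proof}

\section{Remarks on the Groups of Type $E$}\label{sec:E}

We do not know the answer to the Main Problem for $E_6$, $E_7$ and $E_8$. Theorem \ref{rigidgroups} requires a field over which the group has rank exactly one. Our proof uses this in Proposition \ref{points}(b), to keep the points at infinity of the relevant affine lines inside $Y^\circ$. In the other direction, the twisting construction of Proposition \ref{flexible} requires a proper subgroup $H$ and a non-constant polynomial map $G/H\to H$. The groups of type $E$ do not act transitively on spheres, and we have not found such a map. The first case to examine seems to be the existence of a non-constant polynomial map $E_6/F_4\to F_4$.

\end{document}
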